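\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\BM}{\overline{\mathcal M}}
\newcommand{\TT}{\mathcal T}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\hor}{\operatorname{hor}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\wG}{\widetilde\Gamma}

\title[Quadratic differentials and Lefschetz fibrations]{Degenerations of Quadratic Differentials and Lefschetz Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

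\begin{document}

\begin{abstract}
We prove that a relatively minimal Lefschetz fibration of genus $g\geq2$ over a surface of genus $h\geq1$ satisfies $c_1^2\geq\frac{14}{3}(g-1)(h-1)$, whatever its singular fibers are, and that the constant $14/3$ is optimal. This is the sharp symplectic form of Arakelov's positivity theorem; gauge theory had given the constant $2$. The proof counts collisions of zeros of quadratic differentials. The count defines an integer Maslov index for measured foliations which is monotone under shearing, and hence a quasimorphism on a central extension of the mapping class group which no positive Dehn twist can decrease.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{quadratic differential} on a Riemann surface determines a flat metric and two transverse measured foliations. It can degenerate in two ways: its zeros can collide, and the surface can acquire nodes. Chen (\cite{Chen}) and Bainbridge, Chen, Gendron, Grushevsky, and M\"oller (\cite{BCGGM}) described the limits of differentials on nodal curves. Korotkin and Zograf (\cite{KZ}) computed the class of the divisor along which zeros collide. Chen and M\"oller (\cite{CM}) used the fact that zeros never collide on a Teichm\"uller curve to compute its intersection numbers. Here we compare the two kinds of degeneration in order to study families of curves that need not be holomorphic.

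Let $E\to B$ be a \emph{Lefschetz fibration} of a closed oriented four-manifold, with fiber genus $g\geq2$, base genus $h$, and $\delta\geq0$ critical points. We assume that it is \emph{relatively minimal}, i.e.\ every vanishing cycle is essential. Then $E$ is symplectic, and $c_1^2(E)=2e(E)+3\sigma(E)$. If the fibration is holomorphic, Arakelov's positivity theorem (\cite{Arakelov}) gives
$$c_1^2(E)\geq 8(g-1)(h-1).$$
This fails in general, as one sees by reversing the orientation of a Kodaira fibration. Using Seiberg--Witten theory, Li (\cite{Li}) proved for $h\geq1$ that
$$c_1^2(E)\geq 2(g-1)(h-1),$$
extending a result of Kotschick for surface bundles (\cite{Kotschick}). Our main result identifies the correct constant.

\begin{theorem}\label{thm:main}
In the above setting, if $h\geq1$, then
$$c_1^2(E)\geq\frac{14}{3}(g-1)(h-1).$$
The statement is false with any larger constant in place of $14/3$, even if $E$ is required to have singular fibers.
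\end{theorem}

For $\delta=0$ the inequality amounts to $|\sigma|\leq\frac5{18}e$. In that case Hamenst\"adt (\cite{Ham2}) approached the bound $|\sigma|\leq\frac13e$ through bounded cohomology, and Lin (\cite{Lin}, see also \cite{Slope}) showed that the ratio $\sigma/e$ of a Kodaira fibration stays uniformly below $1/3$. We prove what we need about bundles, but they are not the point of this paper. An inequality of Milnor--Wood type, applied over the complement of the critical values, loses a multiple of $g$ at each singular fiber. The content of Theorem~\ref{thm:main} is that singular fibers cost nothing.

The reason is a positivity property of Dehn twists. Let $\kappa=12\lambda-\delta$ be the first Mumford class on $\BM_g$. The class $6\kappa$ defines a central extension
$$1\to\langle z\rangle\to\wG\to\Gamma\to1$$
of the mapping class group $\Gamma$. Every essential simple closed curve $\gamma$ determines a canonical element $T_\gamma\in\wG$ over a Dehn twist, which we call a \emph{positive twist} (see Section~\ref{subsec:twists}).

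\begin{theorem}\label{thm:qm}
There is a homogeneous quasimorphism $\Phi:\wG\to\RR$ of defect at most $10g-10$ such that $\Phi(z)=1$, $\Phi(T_\gamma)=0$, and
$$\Phi(aT_\gamma)\geq\Phi(a)$$
for every $a\in\wG$ and every positive twist $T_\gamma$.
\end{theorem}

We obtain $\Phi$ from flat geometry. Call a measured foliation \emph{trivalent} if its singularities have three prongs and it has no saddle connections. If $F$ and $G$ fill the surface, let $q(F,G)$ be the differential with horizontal foliation $F$ and vertical foliation $G$. Take trivalent foliations $F,G,H$ that fill in pairs. Join $q(F,H)$ to $q(F,G)$ through differentials with horizontal foliation $F$, and do the same after permuting $F,G,H$ cyclically. Up to sign the three arcs form a loop of differentials with simple zeros. Let $c(F,G,H)\in\ZZ$ be the winding number of the discriminant along this loop.

\begin{theorem}\label{thm:index}
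In the above setting, $|c(F,G,H)|\leq5g-5$. Moreover, let $F_s$ be the horizontal foliation after applying $(x,y)\mapsto(x,y+sx)$ to $q(F,G)$. Then $c(F_s,G,H)$ is nonincreasing in $s$, on the set where it is defined.
\end{theorem}

Our model is the Maslov index of Lagrangian subspaces, with its quasimorphism (\cite{BG}) and its monotonicity along positive paths (\cite{Arnold}). Reading the signature from collisions of zeros appears in \cite{Ham1}. The sign computation in Section~\ref{subsec:crossing} is suggested by the flips of triangulations under rotation of a differential (\cite{BS}) and by Keller's green mutations (\cite{Keller}). No gauge theory is used.

Our examples approach $14/3$ only as $g\to\infty$. We do not know the best constant for a fixed $g$, or whether equality can hold in Theorem~\ref{thm:main} when $h\geq2$.

Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:shear} we follow collisions of zeros along a shearing path and prove Theorem~\ref{thm:index}. In Section~\ref{sec:DM} we turn to nodal curves, and prove Theorem~\ref{thm:qm} and the inequality of Theorem~\ref{thm:main}. Section~\ref{sec:optimal} shows that the constant is optimal.

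\section{Preliminaries}\label{sec:prelim}

Throughout the paper we set $d=10g-10$, and we measure arguments of complex numbers in full turns, so that $\arg$ takes values in $\RR/\ZZ$.

\subsection{Quadratic differentials and measured foliations}

Let $\TT$ be the Teichm\"uller space of genus $g$, let $\QQ\to\TT$ be the bundle of nonzero holomorphic quadratic differentials, and let $\QQ^\circ\subset\QQ$ be the locus with simple zeros. Let $\MF$ be the space of nonzero measured foliations. The horizontal foliation of $q$ is denoted by $\hor(q)$. Two foliations $F,G$ \emph{fill} if $i(F,\cdot)+i(G,\cdot)>0$ on $\MF$.

By Hubbard and Masur (\cite{HM}), the map $(X,q)\mapsto(X,\hor(q))$ is a homeomorphism from $\QQ$ to $\TT\times\MF$. We write $q_F(X)$ for its inverse. By Gardiner and Masur (\cite{GM}), the map $q\mapsto(\hor(q),\hor(-q))$ is a homeomorphism from $\QQ$ to the open set of filling pairs. We write $q(F,G)$ for its inverse and $X(F,G)\in\TT$ for the underlying surface.

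The \emph{shear} $u_s$ acts on flat charts by $(x,y)\mapsto(x,y+sx)$. It preserves the vertical measured foliation.

For $q\in\QQ^\circ$, let $\widehat X$ be the double cover on which $\sqrt q$ is defined. The periods of $\sqrt q$ on the anti-invariant homology $H_1^-(\widehat X)$ are local coordinates on $\QQ^\circ$. The difference of the two lifts of a saddle connection $e$ is an integral class $[e]\in H_1^-(\widehat X)$, with period $\pm2\int_e\sqrt q$. We say that $q$ is \emph{general} if parallel saddle connections of $q$ have proportional classes. This holds outside countably many real hypersurfaces, and it is preserved by $u_s$.

\subsection{Leaves in the universal cover}\label{subsec:leaves}

Lift $q$ to the universal cover of the surface. A \emph{singular leaf} is a connected component of the union of the horizontal separatrices. It is a tree whose vertices are zeros. We use the following standard facts (see \cite{Levitt, Wolf}).
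\begin{enumerate}
\item Flat geodesics are quasigeodesics, uniformly for $q$ in a compact set. Hence they have endpoints on the circle at infinity, and locally uniform convergence of geodesics implies convergence of endpoints.
\item The pairs of endpoints of regular leaves and the sets of ends of singular leaves depend only on $\hor(q)$. No two of these sets are linked.
\item The \emph{height} between two zeros is the integral of $|\operatorname{Im}\sqrt q|$ along the geodesic joining them. It is a distance between branch points of the dual $\RR$-tree, so it lies in a countable set depending only on $\hor(q)$. It vanishes exactly when the zeros lie on one singular leaf.
\end{enumerate}
A foliation $F$ is trivalent exactly when every singular leaf has three ends. By (2), in that case $q_F(X)\in\QQ^\circ$ for all $X\in\TT$.

\subsection{Pseudo-Anosov foliations}\label{subsec:pA}

There is a pseudo-Anosov mapping class whose foliations are trivalent (\cite{MS}). Fix its attracting foliation $F_*$, and let $\Omega$ be the set of positive multiples of $\Gamma$-translates of $F_*$. By Thurston's theory (\cite{FLP}), $\Omega$ is dense in $\MF$, and each $G\in\Omega$ fills with every foliation not proportional to it. Moreover, there are $\varphi\in\Gamma$, $\lambda>1$, and a trivalent foliation $G'$ filling with $G$ such that $\varphi G=\lambda G$, and such that $\lambda^{-n}\varphi^{-n}F$ converges to a positive multiple of $G'$ for every $F$ not proportional to $G$.

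\subsection{Double zeros}\label{subsec:double}

Near a double zero of a differential, all nearby differentials can be written as $(\zeta^2-t)\,d\zeta^2$, where the coordinate $\zeta$ and the parameter $t$ vary continuously (\cite[Chapter III]{HM}). The period between the two zeros is $\pm i\pi t/2$. Number the horizontal prongs of $\zeta^2d\zeta^2$ by $1,2,3,4$, in the directions $1,i,-1,-i$. For small $t\neq0$ the picture is as follows.
\begin{itemize}
\item If $\operatorname{Re}t=0$, the two zeros are joined by a horizontal saddle connection. It groups the prongs as $12|34$ if $\operatorname{Im}t>0$, and as $23|41$ if $\operatorname{Im}t<0$. This follows from the reflection symmetry in the line through the zeros.
\item If $\operatorname{Re}t<0$, the leaves passing between the two zeros follow prongs $1$ and $3$. If $\operatorname{Re}t>0$, they follow prongs $2$ and $4$. Indeed, for real $t$ a coordinate axis is such a leaf, and the pair of prongs is locally constant as long as $\operatorname{Re}t\neq0$.
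\end{itemize}

\subsection{The discriminant}\label{subsec:disc}

Let $\omega$ be the relative dualizing sheaf of the universal curve over $\BM_g$, and let $\LL=\langle\omega^2,\omega^3\rangle$ be the Deligne pairing (\cite{Deligne}). It is a line bundle with first Chern class $6\kappa$.

Let $q$ be a section of $\omega^2$ on a stable curve that does not vanish at any node, and let $Z$ be its zero scheme. The section $q$ identifies the fiber of $\LL$ with the norm of $\omega^3|_Z$. The derivative $dq$ is a section of $\omega^3|_Z$, so its norm is an element $D(q)$ of that fiber. This construction works in families, and has the following properties.
\begin{itemize}
\item $D(q)=0$ if and only if $q$ has a multiple zero.
\item $D(rq)=r^dD(q)$. Indeed, the norm of $dq$ has degree $\deg Z=4g-4$ in $r$, and the identification has degree $\deg\omega^3=6g-6$. In particular, $D(-q)=D(q)$.
\item Near a differential with only simple and double zeros, $D$ is a unit times the product of the parameters $t$ of the double zeros, since $(2\sqrt t)(-2\sqrt t)=-4t$.
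\end{itemize}
Fix a trivialization of $\LL$ over the contractible space $\TT$. Then $D$ is a function on $\QQ$, and we write $D_F(X)=D(q_F(X))$.

\subsection{Quasimorphisms}\label{subsec:qm}

We refer to \cite[Chapter 2]{Calegari}. The \emph{defect} of a real function $\psi$ on a group is $\dft(\psi)=\sup|\psi(ab)-\psi(a)-\psi(b)|$. If it is finite, then the homogenization $\lim\psi(a^n)/n$ has defect at most $2\dft(\psi)$. A homogeneous quasimorphism $\psi$ is invariant under conjugation and additive on commuting elements. On a product of $h\geq1$ commutators it is at most $(2h-1)\dft(\psi)$ in absolute value. Finally, if a power of $a$ is a product of commutators, then Bavard's duality theorem (\cite{Bavard}) expresses its stable commutator length as
$$\scl(a)=\sup_\psi\frac{|\psi(a)|}{2\dft(\psi)},$$
where $\psi$ runs over homogeneous quasimorphisms of nonzero defect.

\section{Degenerations along a shearing path}\label{sec:shear}

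\subsection{Lifted foliations}

If $F$ is trivalent, then $D_F$ has no zeros on $\TT$. A \emph{lift} of $F$ is a pair $\hat F=(F,\alpha_F)$, where $\alpha_F:\TT\to\RR$ is a continuous branch of $\arg D_F$. The increment
$$A_F(X,Y)=\alpha_F(Y)-\alpha_F(X)$$
does not depend on the lift, and it is continuous in $(F,X,Y)$ as $F$ ranges over trivalent foliations.

Suppose that trivalent foliations $F$ and $G$ fill. At $X=X(F,G)$ we have $q_G=-q_F$, hence $D_G=D_F$. Therefore
$$m(\hat F,\hat G)=\alpha_F(X)-\alpha_G(X)$$
is an integer. It is antisymmetric and locally constant, and in particular unchanged by rescaling $F$ or $G$. If $F$ and $G$ are proportional, then $\alpha_F-\alpha_G$ is a constant integer, which we again denote by $m(\hat F,\hat G)$. The winding number defined in the introduction is
\begin{equation}\label{eq:c}
c(F,G,H)=m(\hat F,\hat G)+m(\hat G,\hat H)+m(\hat H,\hat F).
\end{equation}
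It is independent of the lifts and of the trivialization of $\LL$, hence $\Gamma$-invariant. It is locally constant on pairwise filling trivalent triples. The right side of \eqref{eq:c} is zero if two of the foliations are proportional.

\begin{example}\label{ex:disk}
Let $F,G,H$ be trivalent foliations in three distinct directions of one differential $q\in\QQ^\circ$. On the Teichm\"uller disk of $q$, the ratio $q_G/q_F$ is a scalar that is never positive. It has a continuous argument $\theta_{FG}\in(0,1)$, which equals $1/2$ at $X(F,G)$. Hence on the disk
$$\alpha_G-\alpha_F=d\left(\theta_{FG}-\tfrac12\right)-m(\hat F,\hat G).$$
Sum this identity over the three pairs. Since $\theta_{FG}+\theta_{GH}+\theta_{HF}$ is $1$ or $2$, we obtain $c(F,G,H)=\pm d/2$.
\end{example}

\subsection{Crossing a saddle connection}\label{subsec:crossing}

Let $(X,q)\in\QQ^\circ$ be general. Put $F=\hor(q)$ and $F_s=\hor(u_sq)$. The foliation $F_s$ is trivalent for all but countably many $s$, and limits in $s$ will be taken through those values. We allow $F$ itself to have saddle connections.

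\begin{lemma}\label{lem:dichotomy}
Either $D_F$ has no zeros on $\TT$, or every singular leaf of $F$ has three or four ends.
\end{lemma}

\begin{proof}
Let $\Lambda\subset X$ be the graph formed by the horizontal saddle connections. Suppose first that $\Lambda$ has no cycle. Two adjacent edges would lift to simple closed curves in $\widehat X$ that cross exactly once, so their classes would not be proportional. Hence the edges are disjoint, and the second alternative holds.

Now suppose that $\Lambda$ has a cycle, and that $D_F$ has a zero. Choose a path $q^r$, $0\leq r\leq1$, starting at $q$, with $\hor(q^r)=F$, such that $q^r\in\QQ^\circ$ exactly for $r<1$. For $r<1$ the zeros move continuously. The heights between them are continuous with values in a countable set, hence constant. Each horizontal saddle connection therefore persists under a small change of $r$ and stays horizontal. No new one appears, because the old ones already connect all zeros at height zero from each other. Thus $\Lambda$ is carried along the path. Its edges keep proportional classes, so the ratios of their lengths are constant.

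As $r\to1$, the distance between some two zeros in the universal cover tends to zero. Their height is then zero, so the geodesic joining them is a fixed path of edges of $\Lambda$. It follows that all edges of $\Lambda$ have length tending to zero. But a cycle in $\Lambda$ is a closed flat geodesic, hence an essential curve, and its length cannot tend to zero while $q^r$ converges in $\QQ$.
\end{proof}

The next lemma says that all collisions of zeros caused by shearing have the same sign.

\begin{lemma}\label{lem:jump}
Suppose that $D_F(Y)\neq0$. Then the limits $A^\pm(X,Y)$ of $A_{F_s}(X,Y)$ as $s\to0^\pm$ exist, and
$$A^+(X,Y)\geq A^-(X,Y).$$
\end{lemma}

\begin{proof}
If $D_F$ has no zeros, both limits equal the increment of $\arg D_F$ from $X$ to $Y$. By Lemma~\ref{lem:dichotomy} we may thus assume that each singular leaf has three or four ends. We call those with four ends \emph{quadrilaterals}, and count them up to deck transformations.

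On $q$, a quadrilateral consists of a horizontal saddle connection $e$ and four rays. Number its ends counterclockwise so that $e$ groups them as $12|34$. If $e$ is drawn from left to right, we may take the rays $1,2,3,4$ to be the continuations of $e$ along its lower right, upper right, upper left, and lower left sides. The leaves of $F_s$ are the lines of slope $-s$ on $q$. Looking at regular leaves that cross $e$ near its midpoint, we find:
\begin{itemize}
\item[$(*)$] $F_s$ has leaves whose endpoints converge to the ends $1,3$ as $s\to0^+$, and leaves whose endpoints converge to the ends $2,4$ as $s\to0^-$.
\end{itemize}

For any $Y\in\TT$, each quadrilateral is realized on $q_F(Y)$ by a double zero, or by a saddle connection of type $12|34$, or by one of type $23|41$. Let $U=\{D_F\neq0\}$. For $Y\in U$ let $n(Y)$ be the number of quadrilaterals of type $23|41$. Then $n(X)=0$. It suffices to show that for $Y,Y'\in U$ the limits exist and satisfy
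\begin{equation}\label{eq:jump}
A^+(Y,Y')-A^-(Y,Y')=n(Y')-n(Y).
\end{equation}

The set $U$ is dense. Indeed, the imaginary parts of the periods of a differential with horizontal foliation $F$ lie in a countable set. The nonprincipal strata have complex dimension less than $6g-6$, so such differentials with a multiple zero lie on countably many manifolds of real dimension less than $\dim_\RR\TT$. Both sides of \eqref{eq:jump} are additive along chains of points of $U$. Since $\TT$ is connected, it is enough to prove \eqref{eq:jump} for $Y,Y'\in U\cap V$, where $V$ is a small ball about an arbitrary point $Y_0\in\TT$.

Consider a double zero of $q_F(Y_0)$. Choose the coordinate of Section~\ref{subsec:double} so that its numbering of prongs agrees with the numbering of ends above. Let $t(s,Y)$ be the parameter of $q_{F_s}(Y)$.

For $s=0$, the height $\frac\pi2|\operatorname{Re}t|$ is continuous on $V$ with values in a countable set. So $t(0,Y)$ is purely imaginary. The singular leaf through the two zeros has its four ends close to those of the given quadrilateral, hence equal to them, because distinct singular leaves are not linked. For $Y\in U\cap V$ its type is therefore $12|34$ if $\operatorname{Im}t(0,Y)>0$, and $23|41$ otherwise. In the same way, a quadrilateral that is not a double zero at $Y_0$ has constant type on $V$.

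We claim that, after shrinking $V$, we have $\operatorname{Re}t(s,Y)<0$ for all $Y\in V$ and all small $s>0$ with $F_s$ trivalent. Otherwise there are $s_j\to0^+$ and $Y_j\to Y_0$ with $\operatorname{Re}t(s_j,Y_j)\geq0$. The inequality is strict, since $F_{s_j}$ is trivalent. By Section~\ref{subsec:double}, the foliations $F_{s_j}$ then have leaves whose endpoints converge to the ends $2,4$. For large $j$ these are linked with the leaves given by $(*)$, which is impossible. The same argument gives $\operatorname{Re}t(s,Y)>0$ for small $s<0$.

Now take a path in $V$ from $Y$ to $Y'$. Along it $t(s,\cdot)$ stays in the left half-plane for small $s>0$, and in the right half-plane for small $s<0$. If the type is $12|34$ at $Y$ and $23|41$ at $Y'$, then the increment of $\arg t$ tends to $1/2$ as $s\to0^+$ and to $-1/2$ as $s\to0^-$. The signs are reversed for the opposite change of type, and both limits are zero if the types agree. Since $D$ is a unit times the product of the parameters $t$, summing over the double zeros gives \eqref{eq:jump}.
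\end{proof}

\subsection{Monotonicity}

Now let $q\in\QQ^\circ$ be arbitrary. Let $X_s$ and $F_s$ be the underlying surface and the horizontal foliation of $u_sq$. Choose a continuous branch $\beta(s)$ of $\arg D(u_sq)$. Whenever $F_s$ is trivalent, define its \emph{transported lift} $\hat F_s$ by $\alpha_{F_s}(X_s)=\beta(s)$.

\begin{proposition}\label{prop:monotone}
Let $a<b$. Suppose that $F_a$, $F_b$ and $H$ are trivalent, and that $H$ fills with both $F_a$ and $F_b$. Then
$$m(\hat F_a,\hat H)\leq m(\hat F_b,\hat H).$$
\end{proposition}

\begin{proof}
Both sides are locally constant in $q$ and $\hat H$. The multiples of the $F_s$ form a nowhere dense subset of $\MF$. Moving $H$ slightly, we may thus assume that $H\in\Omega$ and that $H$ fills with $F_s$ for all $s\in[a,b]$. This is an open condition on $q$. Moving $q$ slightly, we may also assume that $q$ is general, with $F_a$ and $F_b$ still trivalent.

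Put $Y_s=X(F_s,H)$, which is continuous in $s$. When $F_s$ is trivalent,
$$m(\hat F_s,\hat H)=\beta(s)+A_{F_s}(X_s,Y_s)-\alpha_H(Y_s).$$
Fix $s_0\in[a,b]$. The function $D_{F_{s_0}}$ is nonzero at $X_{s_0}$. It is also nonzero at $Y_{s_0}$, where it equals $D_H$. Hence replacing $(X_s,Y_s)$ by $(X_{s_0},Y_{s_0})$ changes the middle term by $o(1)$ as $s\to s_0$. The other two terms are continuous.

Apply Lemma~\ref{lem:jump} to $u_{s_0}q$. The integer $m(\hat F_s,\hat H)$ is constant just to the left of $s_0$ and just to the right of it, and its jump is nonnegative. If $F_{s_0}$ is trivalent, it is constant near $s_0$. The result follows by compactness of $[a,b]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Take $q=q(F,G)$. Then $X(F_s,G)=X_s$, so $m(\hat F_s,\hat G)$ is given by the continuous integer-valued function $\beta(s)-\alpha_G(X_s)$ on $\RR$. It is therefore constant. By \eqref{eq:c} and Proposition~\ref{prop:monotone}, $c(F_s,G,H)$ is nonincreasing.

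For the bound we may assume that $G\in\Omega$, because $c$ is locally constant. Take $\varphi,\lambda,G'$ as in Section~\ref{subsec:pA}. After rescaling $G'$ and $H$, both
$$F^n=\lambda^{-n}\varphi^{-n}F\quad\text{and}\quad H^n=\lambda^{-n}\varphi^{-n}H$$
converge to $G'$. Write $F^n_r=\hor(u_rq(F^n,G))$ and $G'_r=\hor(u_rq(G',G))$. Since $\varphi^{-n}q=q(\lambda^nF^n,\lambda^{-n}G)$, we have
$$\varphi^{-n}F_{r\lambda^{2n}}=\lambda^nF^n_r.$$
For $r\neq0$ outside a countable set, $G'_r$ and all the $F^n_r$ are trivalent. The triple $(F^n_r,G,H^n)$ converges to $(G'_r,G,G')$, which consists of three directions of $q(G',G)$. By Example~\ref{ex:disk}, for large $n$ we get
$$c(F_{r\lambda^{2n}},G,H)=c(F_r^n,G,H^n)=c(G'_r,G,G')=\pm d/2.$$
This holds for values of $r$ of both signs. By monotonicity, $c(F,G,H)$ lies between $-d/2$ and $d/2$.
\end{proof}

\section{Degenerations to nodal curves}\label{sec:DM}

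\subsection{Positive twists}\label{subsec:twists}

For $\varphi\in\Gamma$ we have $D(\varphi q)=J_\varphi(X)D(q)$, where $J_\varphi:\TT\to\CC^*$ describes the action of $\varphi$ on $\LL$. Let $\wG$ be the group of pairs $(\varphi,j)$, where $j$ is a continuous branch of $\arg J_\varphi$. It is the orbifold fundamental group of the complement of the zero section in $\LL|_{\mathcal M_g}$. It acts on lifted foliations by
$$(\varphi,j)\cdot(F,\alpha)=(\varphi F,(\alpha+j)\circ\varphi^{-1}),$$
and this action preserves $m$. Let $z=(\mathrm{id},-1)$, the class of a clockwise loop in a fiber of $\LL$.

Pinch disjoint curves $\gamma_1,\dots,\gamma_k$ to obtain a stable curve, and trivialize $\LL$ on its versal deformation space. Lifting the counterclockwise loops around the $k$ boundary divisors gives commuting elements $T_{\gamma_1},\dots,T_{\gamma_k}\in\wG$. These are the \emph{positive twists}. The element $T_\gamma$ depends only on $\gamma$, since the marked one-nodal curves with vanishing cycle $\gamma$ form a connected space. Twists about curves of the same topological type are conjugate.

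Consider a family of stable curves over a closed oriented surface $B$ of genus $h$, which has $s$ singular fibers and is holomorphic near them. Write $\kappa(B)$ for the degree of $\kappa$. Then
\begin{equation}\label{eq:relation}
[a_1,b_1]\cdots[a_h,b_h]\,w_1\cdots w_s=z^{6\kappa(B)}
\end{equation}
in $\wG$, where $a_i,b_i$ lift the monodromies of standard generators and each $w_j$ is a product of commuting positive twists. A node with local equation $uv=t^k$ contributes $k$ twists. To see \eqref{eq:relation}, choose a continuous section of $\LL$ over $B$ that is nonzero away from one regular value. It lifts the monodromy of the punctured base to $\wG$. Its index at the extra point is $6\kappa(B)$, so the counterclockwise loop around that point goes to $z^{-6\kappa(B)}$.

Positive twists can be realized by shearing. Let $F\in\Omega$, regard $\gamma$ as a measured foliation, and put $q=q(F,\gamma)\in\QQ^\circ$. Its vertical foliation is a single cylinder, say of circumference $\ell$ and width $w$. Let $\mathbb D$ be the Teichm\"uller disk of $q$. Given a lift $\hat F$, let $\beta$ be the branch of $\arg D_\gamma$ on $\mathbb D$ that agrees with $\alpha_F$ at $X(F,\gamma)$.

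\begin{lemma}\label{lem:twist}
The element $T_\gamma$ preserves $\mathbb D$ and $\beta$, and sends $q$ to $u_{-\ell/w}q$. In particular, $T_\gamma\hat F$ is the transported lift $\hat F_{-\ell/w}$.
\end{lemma}

\begin{proof}
The disk $\mathbb D$ is obtained by varying the vector $w+iv$ that crosses the cylinder. Put $\tau=(-v+iw)/\ell$. The corresponding surface is plumbed from a one-nodal curve with parameter $t=e^{2\pi i\tau}$. The differential with fixed circumference $\ell$ extends over $t=0$ to a section of $\omega^2$ that has simple zeros and does not vanish at the node. Its discriminant therefore trivializes $\LL$ over the $t$-disk, and it has argument $\beta$. So $T_\gamma$ is the lift of $\tau\mapsto\tau+1$ that preserves $\beta$. Finally, $u_s$ changes $\tau$ by $-sw/\ell$.
\end{proof}

\subsection{The quasimorphism}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
Fix a lift $\hat F_*$. Any two elements of $\Omega$ fill or are proportional, so we can define
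$$\Phi_0(a)=m(\hat F_*,a\hat F_*),\qquad a\in\wG.$$
By \eqref{eq:c} and the invariance of $m$,
$$\Phi_0(a)+\Phi_0(b)-\Phi_0(ab)=c(F_*,aF_*,abF_*).$$
Thus $\Phi_0$ has defect at most $d/2$ by Theorem~\ref{thm:index}. Its homogenization $\Phi$ has defect at most $d$, and $\Phi(z)=1$.

Apply Lemma~\ref{lem:twist} with $F=F_*$. As in Example~\ref{ex:disk}, we have $|\alpha_{F_*}-\beta|<d/2$ on $\mathbb D$. Since $T_\gamma$ preserves $\beta$, the same bound holds for the lift $T_\gamma^n\hat F_*$. For $n\neq0$ the point $X(F_*,T_\gamma^nF_*)$ lies on $\mathbb D$. Hence $|\Phi_0(T_\gamma^n)|<d$, and $\Phi(T_\gamma)=0$.

For the last assertion, choose a trivalent $H\notin\Omega$, which is possible because $\Omega$ has countably many projective classes. Then every translate of $H$ fills with every element of $\Omega$. Put $\Psi(a)=m(\hat H,a\hat F_*)$. By Theorem~\ref{thm:index} the difference $\Psi-\Phi_0$ is bounded, so $\Phi$ is also the homogenization of $\Psi$.

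Let $a,b\in\wG$. By Lemma~\ref{lem:twist}, $T_\gamma b\hat F_*$ is obtained from $b\hat F_*$ by transport along a shear with negative parameter. Proposition~\ref{prop:monotone} and the antisymmetry of $m$ give
$$\Psi(aT_\gamma b)=m(a^{-1}\hat H,T_\gamma b\hat F_*)\geq m(a^{-1}\hat H,b\hat F_*)=\Psi(ab).$$
Deleting the twists one at a time, we get $\Psi((aT_\gamma)^n)\geq\Psi(a^n)$. Divide by $n$ and let $n\to\infty$.
\end{proof}

\subsection{Lefschetz fibrations}

\begin{proof}[Proof of Theorem~\ref{thm:main}, the inequality]
By Smith (\cite{Smith}), a relatively minimal Lefschetz fibration is induced by a map $B\to\BM_g$, which may be taken holomorphic near the critical values, and its signature is $4\lambda(B)-\delta$. Since $\kappa=12\lambda-\delta$ and $e(E)=4(g-1)(h-1)+\delta$, we have
\begin{equation}\label{eq:c1}
c_1^2(E)=8(g-1)(h-1)+\kappa(B).
\end{equation}
Apply $\Phi$ to \eqref{eq:relation}. By Theorem~\ref{thm:qm}, deleting the positive twists does not increase its value. Hence
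$$6\kappa(B)\geq\Phi([a_1,b_1]\cdots[a_h,b_h])\geq-(2h-1)d.$$
Use this for the pullback of $E$ to an unramified cover of $B$ of degree $k$. It gives $6k\kappa(B)\geq-(k(2h-2)+1)d$. Letting $k\to\infty$, we obtain
$$\kappa(B)\geq-\frac{10}3(g-1)(h-1).$$
Together with \eqref{eq:c1}, this proves the inequality.
\end{proof}

\begin{remark}\label{rem:upper}
Suppose that $\chi=2h-2+s$ and $s$ are positive. For any homogeneous quasimorphism $\psi$ on $\wG$ with $\psi(z)=1$, Relation~\eqref{eq:relation} gives
\begin{equation}\label{eq:MW}
\Big|6\kappa(B)-\sum_j\psi(w_j)\Big|\leq\chi\dft(\psi).
\end{equation}
Indeed, for $h\geq1$ the commutators contribute at most $2h-1$ defects and the product $w_1\cdots w_s$ at most $s-1$. For $h=0$ one moves $w_s$ to the right side. Taking $\psi=\Phi$ gives $|\kappa(B)|\leq\frac56(2g-2)\chi$, to be compared with Vojta's bound $(2g-2)\chi$ for holomorphic families (\cite{Vojta}). This estimate does not use positivity, and it deteriorates as $s$ grows.
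\end{remark}

\section{Optimality of the constant}\label{sec:optimal}

We start from Teichm\"uller curves with few nodes, and then trade the nodes for a small number of handles in the base.

\subsection{Teichm\"uller curves with few nodes}

\begin{proposition}\label{prop:curves}
For every $\varepsilon>0$ there are $g\geq2$ and a holomorphic family of stable curves of genus $g$ over a compact curve $B$, with $s>0$ singular fibers and $\chi=2h-2+s>0$, such that all nodes are nonseparating and
$$6\kappa(B)=d\chi,\qquad \delta\leq\varepsilon(2g+1)\chi.$$
Here $\delta$ is the total number of twists in \eqref{eq:relation}.
\end{proposition}

\begin{proof}
Give the pillowcase $(\CC/(\ZZ+i\ZZ))/\pm1$ an orbifold point of order three at the image of $0$, and of order two at the other corners. Its orbifold fundamental group is the Fuchsian group
$$\Delta=\langle x_1,x_2,x_3,x_4\mid x_1^2,\ x_2^2,\ x_3^2,\ x_4^3,\ x_1x_2x_3x_4\rangle.$$
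It is residually finite, and $x_1x_2$ has infinite order. So there is a torsion-free characteristic subgroup $N$ of finite index such that the order $M$ of $x_1x_2$ in $\Delta/N$ satisfies $M>6$ and $18/M^2\leq\varepsilon$. The corresponding cover $X$ has degree $12(g-1)$, where $g$ is its genus. The pullback $q$ of the flat structure has cone angles $2\pi$ and $3\pi$, so its zeros are simple.

The affine action of $\PSL_2(\ZZ)$ on the pillowcase lifts to $X$, because $N$ is characteristic. Choose a torsion-free subgroup of finite index in the group of lifts whose parabolic elements are multitwists. Let $k$ be the index of its image in $\PSL_2(\ZZ)$. The quotient of the Teichm\"uller disk carries a family of curves that extends stably over the cusps. We have $\chi=k/6$, and the widths of the cusps add up to $k$.

The computation of $\kappa(B)$ is the usual one for Teichm\"uller curves (compare \cite{CM}). The differential $q_\tau=(dx+\tau\,dy)^2$ transforms like $d\tau$ under the modular group. At a cusp placed at infinity, it extends to a section of $\omega^2$ with simple zeros that does not vanish at the nodes. Hence the line bundle that it spans is the logarithmic canonical bundle of $B$, of degree $\chi$. The discriminant identifies the $d$-th power of this bundle with $\LL|_B$. Thus $6\kappa(B)=d\chi$.

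All rational directions are equivalent under $\PSL_2(\ZZ)$, so to describe the singular fibers we may use the horizontal one. The pillowcase is a horizontal cylinder of circumference $1$ and height $1/2$, with core $x_1x_2$. Its preimage consists of $12(g-1)/M$ cylinders, each of modulus $1/(2M)$. The number of twists at a cusp is its width times the sum of the moduli. Therefore
$$\delta=k\cdot\frac{6(g-1)}{M^2}=\frac{36(g-1)}{M^2}\chi\leq\varepsilon(2g+1)\chi.$$

Finally, consider the graph dual to the core curves of these cylinders. The group $\Delta/N$ acts transitively on its edges. The valences of its vertices are the indices of $\langle x_1x_2\rangle$ in $\langle x_1,x_2\rangle$ and in $\langle x_3,x_4\rangle$, taken in $\Delta/N$. Neither index is one, since a cyclic group generated by elements of order two or three has order at most six. So the graph has a cycle. By transitivity every edge lies on a cycle, i.e.\ every core curve is nonseparating.
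\end{proof}

\subsection{Closing the cusps}

The use of a periodic element below is a standard way to bound quasimorphisms on Dehn twists (compare \cite{CMS}).

\begin{proof}[Proof of Theorem~\ref{thm:main}, optimality]
Fix $0<\varepsilon<1$, and take $g$ and $B$ from Proposition~\ref{prop:curves}. Let $\psi$ be a homogeneous quasimorphism on $\wG$ with $\psi(z)=1$. Let $p$ be its common value on the nonseparating positive twists.

The difference $\psi-\Phi$ vanishes on $z$, so it descends to $\Gamma$. It has defect at most $\dft(\psi)+d$, and it takes the value $p$ on the images of the nonseparating positive twists. Take a chain of $2g+1$ nonseparating curves. Let $a$ be the product of the twists about the odd-numbered curves, and $b$ the product for the even-numbered ones. The factors of $a$ commute, as do those of $b$, and $ab$ has finite order in $\Gamma$ by the chain relation. Hence
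$$(2g+1)|p|\leq\dft(\psi)+d.$$
On the other hand, \eqref{eq:MW} applied to $B$ gives $|d\chi-p\delta|\leq\chi\dft(\psi)$. Combining the two estimates, we get $d\leq\dft(\psi)+\varepsilon(\dft(\psi)+d)$, that is,
$$\dft(\psi)\geq\frac{1-\varepsilon}{1+\varepsilon}\,d.$$

In particular every homomorphism $\wG\to\RR$ vanishes on $z$, so a power of $z$ is a product of commutators. Bavard's theorem, with $\Phi$ supplying the lower bound, gives
$$\frac1{2d}\leq\scl(z)\leq\frac{1+\varepsilon}{1-\varepsilon}\cdot\frac1{2d}.$$
Thus for a sequence of integers $n\to\infty$, the element $z^{-n}$ is a product of $h_n$ commutators, with $h_n/n\to\scl(z)$. Each such relation defines a surface bundle $E_n$ over a surface of genus $h_n$, and $6\kappa=-n$ for this bundle by \eqref{eq:relation}. By \eqref{eq:c1},
$$\lim_{n\to\infty}\frac{c_1^2(E_n)}{(g-1)(h_n-1)}=8-\frac1{6(g-1)\scl(z)}\leq8-\frac{10}3\cdot\frac{1-\varepsilon}{1+\varepsilon}.$$
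The right side tends to $14/3$ as $\varepsilon\to0$.

To obtain examples with singular fibers, take the fiber sum of $E_n$ with a fixed nontrivial Lefschetz fibration of genus $g$ over the sphere. This changes $c_1^2$ by a constant independent of $n$, so the limit is the same.
\end{proof}

\end{document}
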